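\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbf Z}\def\qp{\mathbf Q_p}\def\zp{\mathbf Z_p}\def\fp{\mathbf F_p}
\def\O{\mathcal O}\def\g{\mathfrak g}\def\h{\mathfrak h}\def\m{\mathfrak m}
\def\fl{\mathfrak l}\def\fn{\mathfrak n}\def\fa{\mathfrak a}
\def\eps{\varepsilon}\def\la{\mathrm{la}}\def\GL{\mathrm{GL}}
\def\cN{\mathcal N}\def\cZ{\mathcal Z}\def\cL{\mathcal L}\def\cC{\mathcal C}
\def\cU{\mathcal U}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cW{\mathcal W}
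\def\BB{\mathbb B}\def\DD{\mathbb D}\def\XX{\mathbb X}\def\YY{\mathbb Y}\def\bC{\mathbf C}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\spe}{sp}

\title{Universal unitary completions of locally analytic vectors for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite extension of $\qp$. We prove that an admissible unitary Banach representation of $\GL_n(F)$ with an infinitesimal character, and without quotients of small Gelfand--Kirillov dimension, is the universal unitary completion of its locally analytic vectors. We also prove that these are generated by the analytic vectors of a single radius. This extends to all $n$ a theorem of Colmez and Dospinescu for $\GL_2(\qp)$, and it applies to the candidates for the $p$-adic local Langlands correspondence obtained by patching. The main ingredient is a Hartogs theorem for nilpotent Higgs fields on the Fargues--Fontaine curve.
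\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Representations of $p$-adic groups on $p$-adic vector spaces enter the Langlands programme in two forms. Completed cohomology and patching produce unitary Banach representations, while eigenvarieties, $(\varphi,\Gamma)$-modules over the Robba ring and differential operators see locally analytic ones. One passes from the first kind to the second by taking locally analytic vectors. The purpose of this article is to show that, for $\GL_n$ over a $p$-adic field, one can also go back.

\subsection{Background}

Let $F$ be a finite extension of $\qp$ of degree $f$, let $n\geq2$, and put $G=\GL_n(F)$. We see its Lie algebra $\g$ as a Lie algebra over $\qp$, and we write $Z(\g)$ for the centre of the enveloping algebra. Representations have coefficients in a finite extension $K$ of $\qp$.

If $\Pi$ is an admissible Banach representation, Schneider and Teitelbaum \cite{ST} showed that the space $\Pi^\la$ of locally analytic vectors is dense, and that $\Pi\mapsto\Pi^\la$ is exact. Rodrigues Jacinto and Rodr\'iguez Camargo \cite{RJRC} extended this functor to solid representations of compact $p$-adic Lie groups and proved that it preserves group cohomology. So nothing is lost as long as one tests against the trivial representation. The next question is whether $\Pi^\la$ remembers $\Pi$ itself. Following Emerton \cite{Eme}, we say that a unitary $\Pi$ is the \emph{universal unitary completion} of $\Pi^\la$ if every continuous equivariant map from $\Pi^\la$ to a unitary Banach representation extends to $\Pi$. One can think of this property as a $p$-adic counterpart of the Casselman--Wallach globalisation theorem.

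The property is not formal. It forces $Z(\g)$ to act continuously on $\Pi$, so it fails for the continuous functions on a compact quotient of $G$ by a discrete subgroup. Colmez and Dospinescu \cite{CD} proved it for the admissible unitary representations of $\GL_2(\qp)$ which have a central character and are residually of finite length. Their proof uses the description of these representations by $(\varphi,\Gamma)$-modules, which has no known analogue for $n\geq3$.

There are related finiteness results for other groups. Locally analytic principal series and the coherent cohomology of Drinfeld spaces have resolutions by compactly induced representations \cite{KS,LSW}. For $\GL_2(F)$ and $p>2$, an infinitesimal character bounds the Gelfand--Kirillov dimension \cite{Sor} and implies finite length \cite{Din}. To our knowledge, the theorem of \cite{CD} was not known for the representations of $\GL_n(F)$, $n\geq3$, which are expected to correspond to irreducible Galois representations.

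\subsection{Statement of the main results}

\subsubsection{Universal completions}

Put $\delta=fn(n-1)/2$, the dimension of the flag manifold of $G$. By the dimension of an admissible Banach representation we mean its Gelfand--Kirillov dimension.

\begin{theorem}[\S\ref{ss:proof}]\label{thm:main}
Let $\Pi$ be an admissible unitary Banach representation of $G=\GL_n(F)$. Suppose that
\begin{itemize}
\item[(a)] $\Pi^\la$ is killed by an ideal of finite codimension of $Z(\g)$;
\item[(b)] $\Pi$ has no non-zero quotient of dimension less than $\delta$.
\end{itemize}
Then the following hold.
\begin{enumerate}
\item $\Pi$ is the universal unitary completion of $\Pi^\la$.
\item $\Pi^\la$ is generated, as an abstract $G$-module, by the analytic vectors of a single radius.
\item $\Pi$ has an open bounded $G$-stable lattice whose reduction modulo $p$ is finitely generated over $G$.
\end{enumerate}
\end{theorem}

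Under (a) the dimension of $\Pi$ is at most $\delta$ (Corollary \ref{cor:GK}). So for irreducible $\Pi$, condition (b) says that the dimension is as large as possible.

\begin{corollary}
For $\Pi$ as in Theorem \ref{thm:main} and any admissible unitary $\Pi'$ we have
\[\Hom_G(\Pi,\Pi')=\Hom_G(\Pi^\la,\Pi'^{\la}).\]
In particular, two representations satisfying \textup{(a)} and \textup{(b)} are isomorphic as soon as their locally analytic vectors are.
\end{corollary}

\subsubsection{The $p$-adic Langlands correspondence}

For $p\nmid 2n$, Caraiani, Emerton, Gee, Geraghty, Pa\v{s}k\=unas and Shin \cite{CEG} attach to a continuous representation $r:\mathrm{Gal}(\overline F/F)\to\GL_n(K)$ an admissible unitary representation $V(r)$ of $G$. The construction involves global choices, which can be arbitrary in the next statement.

\begin{theorem}[\S\ref{ss:patch}]\label{thm:patch}
If $\Hom(r,r(1))=0$, then $V(r)$ satisfies \textup{(a)} and \textup{(b)}. Hence $V(r)$ is the universal unitary completion of $V(r)^\la$.
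\end{theorem}

\subsubsection{A Hartogs theorem}

The dual $M$ of a lattice in $\Pi$ carries valuations $v_\eps$, which are dual to the norms on the analytic vectors of the various radii. As in \cite{CD}, we deduce Theorem \ref{thm:main} from a comparison of consecutive radii.

\begin{theorem}[Theorem \ref{thm:estimate}]\label{thm:introestimate}
Let $\Pi$ be as in Theorem \ref{thm:main}. For a suitable lattice, there are a finite set $S\subset G$ and a constant $c_0$ such that, for all small $\eps\in p^{\Z}$ and all $\mu\in M[1/p]$,
\[v_{\eps/p}(\mu)\geq\min_{g\in S}v_\eps(g^{-1}\mu)-c_0\eps.\]
\end{theorem}

Let us explain the idea. As $\eps\to0$, the module $M$ looks more and more like a coherent sheaf on the space of characters of the additive group $\g$ in characteristic $p$. This is a space of Higgs fields on the trivial bundle over the Fargues--Fontaine curve, and $v_\eps$ is the supremum norm on a ball. Condition (a) forces the support into the nilpotent cone. The estimate would be easy to believe if the $G$-translates of a ball covered this cone, but for $n\geq3$ they do not. For instance, if $x$ and $y$ are $F$-linearly independent sections, then
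\[\begin{pmatrix}0&x&0\\y&0&x\\0&-y&0\end{pmatrix}\]
is nilpotent and preserves no non-zero proper subspace of $F^3$.

We prove instead that every regular nilpotent Higgs field can be reached from these translates by repeatedly filling in analytic curves (Theorem \ref{thm:hull}). The curves are orbits of Hitchin flows. They can be continued to infinity for the same reason that the Gross--Hopkins period map \cite{GH} is surjective. A maximum principle, which is where (b) is used, then gives the estimate.

Several ideas come from elsewhere. Microlocal methods for Iwasawa algebras are developed in \cite{AW}, and characteristic $p$ is used as the boundary of the locally analytic theory in \cite{JN,Por}. That an infinitesimal character constrains the support modulo $p$ is the theme of \cite{Sor}. Higgs bundles on the curve are studied in \cite{Fon}, and our dimension count follows the pattern of the global nilpotent cone \cite{Lau}. We do not know whether (b) can be removed, and we make no claim about higher $\Ext$ groups.

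\subsection{Organisation of the paper}

Section \ref{s:rec} fixes notation and lists the standard facts that we use. In Section \ref{s:cone} we compute the dimension of the nilpotent cone and show that it contains the singular support. Section \ref{s:hartogs} is purely geometric and proves the Hartogs theorem. In Section \ref{s:micro} we turn it into Theorem \ref{thm:introestimate}. The main theorems are deduced in Section \ref{s:app}.

\section{Recollections}\label{s:rec}

Restriction of scalars changes neither the hypotheses nor the conclusions of Theorem \ref{thm:main}, so we take $K=\qp$ until \S\ref{ss:patch}. We put $d=\dim\g=fn^2$ and $c=d-\delta$. A bar denotes reduction modulo $p$.

\subsection{Valuations on Iwasawa modules}\label{ss:val}

Let $\h=p^2M_n(\O_F)$, $H_N=1+p^N\h$ and $\Lambda_N=\zp[[H_N]]$. The group $H=H_0$ is uniform and $H_N=H^{p^N}$. We put $\Lambda=\Lambda_0$, and we write $\m$ and $\m_N$ for the maximal ideals of $\Lambda$ and $\Lambda_N$.

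For $X\in\g$, let $[X]$ be the corresponding element of the group algebra of the \emph{additive} group $\g$. Fix a basis $X_1,\dots,X_d$ of $\h$ and put $b_i=[X_i]-1$, so that $\zp[[\h]]=\zp[[b_1,\dots,b_d]]$. The chart $X\mapsto1+p^NX$ identifies $\zp[[\h]]$ with $\Lambda_N$ as a $\zp$-module. In this chart, right multiplication by $h=1+p^NY$ is the map
\begin{equation}\label{eq:action}
a\longmapsto[Y]\cdot h_*(a),
\end{equation}
where $h_*$ is the ring automorphism induced by $X\mapsto Xh$.

For $0<\eps<1/2$ let $v_\eps$ be the Gauss valuation on $\zp[[\h]][1/p]$ with $v_\eps(p)=1$ and $v_\eps(b_i)=\eps$, and transport it to $\Lambda[1/p]$. Let $\mathbf b_i\in\Lambda$ correspond to $b_i$. By \eqref{eq:action}, the ordered monomial $\mathbf b^\alpha$ has the same symbol as $b^\alpha$. So $v_\eps$ is the valuation of radius $p^{-\eps}$ of \cite[\S4]{ST}, and $\gr\Lambda=(\gr\overline\Lambda)[\pi]$, where $\pi$ is the symbol of $p$ and $\gr\overline\Lambda$ is a polynomial ring in $d$ variables. If $p^N\eps<1/2$, then the $\mathbf b^\alpha$ with all $\alpha_i<p^N$ form an orthogonal basis of $\Lambda$ over $\Lambda_N$, and the restriction of $v_\eps$ to $\Lambda_N$ is $v_{p^N\eps}$ in the chart of $H_N$.

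Let $Q$ be a finitely generated $p$-torsion free $\Lambda$-module. Choose generators $e_i$ and integers $n_i$. We give $Q[1/p]$ the quotient valuation $v_\eps$ in which $e_i$ has weight $\eps n_i$, and $\overline Q$ the good filtration $\overline v$ in which $e_i$ has weight $n_i$. Another choice changes $v_\eps$ by $O(\eps)$, uniformly on $Q[1/p]$. We take $n_i=0$ unless we say otherwise.

\begin{lemma}\label{lem:gr}
For $\eps$ small enough the following hold.
\begin{enumerate}
\item $v_\eps(\mu)\leq\eps\,\overline v(\overline\mu)$ for all $\mu\in Q$.
\item If $M\subset Q$ and $Q/M$ is $p$-torsion free, then the valuations $v_\eps$ of $M$ and of $Q$ differ by $O(\eps)$ on $M[1/p]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We allow arbitrary weights. Lift the first three terms of a graded free resolution of $\gr\overline Q$ to a filtered resolution of $\overline Q$ and then, by flatness, to a resolution of $Q$. Only finitely many matrix entries occur. So for small $\eps$, the graded complex for $v_\eps$ is the original one with $\pi$ adjoined. It is exact in the middle, hence $\gr Q=(\gr\overline Q)[\pi]$ for the quotient valuation computed with coefficients in $\Lambda$. As there is no $\pi$-torsion, this valuation is the restriction of $v_\eps$, and (1) follows. For (2), choose generators and weights on $M$ which give the filtration induced from $\overline Q$. Then $\gr M\to\gr Q$ is injective.
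\end{proof}

Let $\Pi$ be an admissible Banach representation with an $H$-stable open bounded lattice $\Pi^0$, and let $M=\Hom(\Pi^0,\zp)$. Let $\Pi_\eps\subset\Pi$ be the space of $v_\eps$-continuous functionals on $M[1/p]$. It is a Banach space for
\[v_\eps(x)=\inf_{\alpha,i}\big(v_p\langle\mathbf b^\alpha e_i,x\rangle-\eps|\alpha|\big).\]
By \cite[Theorem 7.1]{ST}, we have $\Pi^\la=\varinjlim_{\eps\to0}\Pi_\eps$, with dual $\mathcal D\otimes_\Lambda M$. Here $\mathcal D$ is the algebra of locally analytic distributions on $H$, which is flat over $\Lambda$. The $\Pi_\eps$ are cofinal with the spaces of analytic vectors used in \cite[\S4]{RJRC}. For $x\in\Pi^\la$, the number $v_\eps(x)$ increases, as $\eps\to0$, to the valuation $v(x)$ defined by $\Pi^0$.

\subsection{Dimension theory}\label{ss:dim}

The rings $\Lambda$ and $\Lambda[1/p]$ are Auslander regular \cite{Ven}. The grade $j(M)$ of a finitely generated module is the least $i$ with $\Ext^i_\Lambda(M,\Lambda)\neq0$, and $M$ is \emph{pure} if all its non-zero submodules have the same grade. With the notation above,
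\[\dim\Pi=\dim\gr\overline M=d-j(M).\]
We use two facts from \cite[Appendix IV]{Bj}. If $j(M)=i$, then $\Ext^i_\Lambda(M,\Lambda)$ is pure of grade $i$. If moreover $M$ is pure, then $M$ embeds in $\Ext^i_\Lambda(\Ext^i_\Lambda(M,\Lambda),\Lambda)$ with cokernel of grade at least $i+2$. None of these notions changes when $H$ is shrunk.

\subsection{The Fargues--Fontaine curve}\label{ss:FF}

The letter $C$, with or without decorations, denotes a complete algebraically closed non-archimedean field of characteristic $p$. We write $t(C'/C)$ for the transcendence degree of the residue extension. For a perfectoid space $T$ over $\fp$, let $\XX_T$ be the base change to $F$ of the curve for $\qp$, and let $\cL$ be the pullback of $\O(1)$. Thus $\XX_C$ is the curve for $F$, and $\deg\cL=f$. We use the following facts from \cite{FF} and \cite[II, III.2]{FS}.

Every bundle $E$ on $\XX_C$ is a direct sum of stable bundles $\O(\lambda)$. If its slopes are $\leq0$, then $H^0(E)$ is a finite dimensional $F$-vector space which does not change when $C$ is enlarged. In a family of bundles of rank $n$, the locus where the fibre is trivial is a partially proper open subspace, and over it the trivialisations form a pro-\'etale $G$-torsor.

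The groups $H^i(E)$ are Banach--Colmez spaces \cite{Col}, whose dimensions satisfy $h^0(E)-h^1(E)=\deg E$. A Banach--Colmez space of dimension $a$ over $C$ differs from the affine $a$-space by finite dimensional $\qp$-vector spaces. Hence each of its points is defined over a field $C'$ with $t(C'/C)\leq a$, and it has a \emph{generic} point, defined over no field $C'$ with $t(C'/C)<a$.

\section{The nilpotent cone}\label{s:cone}

\subsection{Higgs fields}

Let $A_m=\fp[[p^{-m}\h]]$, and let $A_\infty=\fp[[b_1^{1/p^\infty},\dots,b_d^{1/p^\infty}]]$ be the $(b_1,\dots,b_d)$-adic completion of $\fp[\g]$. These rings are flat over $A_0$. If $T=\Spa(R,R^+)$ is perfectoid, a continuous homomorphism $A_\infty\to R^+$ is the same as a $\qp$-linear map $\g\to1+R^{\circ\circ}$. The map $\log[\,\cdot\,]$ identifies $1+R^{\circ\circ}$ with $H^0(\O(1))$ \cite[II.2.2]{FS}. By the trace form, such a homomorphism is therefore the same as a \emph{Higgs field}
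\[\xi:\O^n\to\O^n\otimes\cL\quad\text{on }\XX_T.\]
The group $G$ acts by conjugation. Over a field we put $v(\xi)=\min_iv(b_i(\xi))$. Let $\cN$ be the functor of Higgs fields with $\xi^n=0$. We call $\xi\in\cN(C)$ \emph{regular} if $\xi^{n-1}\neq0$.

\begin{lemma}\label{lem:ideal}
Let $I\subset A_\infty$ be the ideal of functions vanishing on $\cN$. Then $\cN$ is the zero locus of $I$.
\end{lemma}

\begin{proof}
Consider the perfectoid polydisc $\{|b_i|\leq|s|\}$ over $\fp((s^{1/p^\infty}))$. The entries of $\xi^n$ have coordinates in $H^0(\O(n))$. So they vanish if and only if they vanish at $n+1$ given distinct points of the curve for $\qp$. We take the points $p=[s^i]$, for $n+1$ values of $i$ prime to $p$. Each of these conditions is Zariski closed in an untilt of the polydisc, hence in the polydisc itself by \cite[Theorem 7.4, Remark 7.5]{BS}. If a function $\sum_ia_is^i$, with $a_i\in A_\infty$, vanishes on this closed subset, then each $a_i$ lies in $I$. To see this, evaluate at $\xi\in\cN(C)$ and at a Gauss point of the variable $s$ of radius close to $1$. Since every Higgs field lies in the polydisc for a suitable value of $s$, the lemma follows.
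\end{proof}

\subsection{Dimension of the cone}

\begin{proposition}\label{prop:dim}
Let $C\subset C'$ and $\xi\in\cN(C')$, and suppose that $\xi$ is not defined over a smaller field containing $C$. Then $t(C'/C)\leq\delta$, and the inequality is strict if $\xi$ is not regular.
\end{proposition}

\begin{proof}
Filter $E=\O^n$ by the kernels of the powers of $\xi$. The graded bundle is isomorphic to a graded bundle $L=\bigoplus L_i$ defined over $C$. Put $\fn_j=\bigoplus_i\mathcal Hom(L_{i+j},L_i)$ for $j\geq0$, and let $r=\sum_{j\geq1}\rk\fn_j$. Then $fr\leq\delta$, with equality only if $\xi$ is regular. We show that $t(C'/C)\leq fr$.

Fix a closed point $x$ of $\XX_C$ with local parameter $\tau$, and denote completion at $x$ by a hat. Away from $x$ the filtration splits. So there is an isomorphism $\alpha:E\cong L$ away from $x$ which respects the filtrations, and whose graded map is an isomorphism on the whole curve. For a large integer $a$, it carries $\widehat E$ to $\nu\widehat L$ with
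\[\nu=1+\textstyle\sum_{j\geq1}\nu_j,\qquad\nu_j\in\tau^{-ja}\widehat\fn_j.\]
Write $\alpha\xi\alpha^{-1}=\sum_{j\geq1}\xi_j$. Its conjugate by $\nu^{-1}$ is integral at $x$, so $\xi_{j+1}\in H^0(\fn_{j+1}\otimes\cL(jax))$. We call the pair $(\nu\widehat L,\alpha\xi\alpha^{-1})$ a presentation of $\xi$. We enlarge $a$ so that, for $j\geq1$, the bundles $\fn_j(jax)$ and $\fn_{j+1}\otimes\cL(jax)$ have no $H^1$.

We first bound the field of definition of a presentation. The maps $\xi_1:L_{i+1}\to L_i\otimes\cL$ are injective, so $\mathrm{ad}\,\xi_1:\fn_j\to\fn_{j+1}\otimes\cL$ is generically surjective for all $j\geq0$. It is therefore surjective on $H^1$. The section $\xi_1$ contributes at most $h^0(\fn_1\otimes\cL)$ to the transcendence degree. Suppose that $\xi_1,\dots,\xi_j$ and $\nu_1,\dots,\nu_{j-1}$ have been adjoined. The integrality condition in degree $j+1$ says that $(\nu_j,\xi_{j+1})$ lies in a given fibre of the map
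\[\tau^{-ja}\widehat\fn_j/\widehat\fn_j\ \oplus\ H^0(\fn_{j+1}\otimes\cL(jax))\longrightarrow(\tau^{-ja}\widehat\fn_{j+1}/\widehat\fn_{j+1})\otimes\cL,\qquad(\nu_j,\xi_{j+1})\mapsto[\xi_1,\nu_j]+\xi_{j+1}.\]
This map is surjective by the statement on $H^1$, so its fibres have dimension $ja\rk\fn_j+\deg(\fn_{j+1}\otimes\cL)$. We can change $\nu_j$ by any element of $\widehat\fn_j$, and the higher terms accordingly, without changing $\nu\widehat L$. By induction, every presentation is defined over a field $C_1$ with
\[t(C_1/C)\leq t_1:=h^0(\fn_1\otimes\cL)+\textstyle\sum_{j\geq1}\big(ja\rk\fn_j+\deg(\fn_{j+1}\otimes\cL)\big).\]

Next, let $\fn_0^+$ be the part of $\fn_0$ of positive slope. Its sections are nilpotent. Let $g$ be a generic point, over $C'$, of the group $1+H^0(\fn_0^+)+\sum_{j\geq1}H^0(\fn_j(jax))$, which has dimension
\[t_2=h^0(\fn_0)+\textstyle\sum_{j\geq1}(ja\rk\fn_j+\deg\fn_j).\]
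Take the field $C_1$ for the presentation given by $g\alpha$. This presentation defines a trivial bundle over $C_1$, and $g\alpha$ is a trivialisation of it over a larger field. By \S\ref{ss:FF}, $g\alpha$ is defined over $C_1$. Hence so is $\xi$, which gives $C'\subset C_1$, and then so are $\alpha$ and $g$. Therefore $t(C'/C)\leq t_1-t_2$. Since $h^1(\fn_1\otimes\cL)\leq h^1(\fn_0)$ and $\deg\fn_0=0$, we find
\[t_1-t_2\leq\textstyle\sum_{j\geq0}\big(\deg(\fn_{j+1}\otimes\cL)-\deg\fn_j\big)=fr.\qedhere\]
\end{proof}

\subsection{Models}\label{ss:models}

Let $\DD$ be the locus $s\neq0$ in $\Spa A_0[[s]]$. It is an open polydisc over $\fp((s))$, and its points are represented by pairs $(\xi,s)$ of a Higgs field and a pseudo-uniformiser. Let $\cZ=|\cN\times\Spd\fp((s))|$ be the closed subset of $\DD$ where $\xi$ is nilpotent. For a lattice $\fl\subset\g$ we define the ball
\[\BB(\fl)=\{\,|[X]-1|\leq|s|\text{ for all }X\in\fl\,\}\subset\DD.\]
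We have $g\BB(\fl)=\BB(g\fl g^{-1})$ and $\BB(\fl)\subset\BB(p\fl)$.

A \emph{model} is the blow-up $\cX$ of $\Spec A_0[[s]]$ along an ideal $\fa$ which is primary to the maximal ideal. There is a specialisation map $\spe$ from $\DD$ to the exceptional fibre. We say that $\cX$ is \emph{adapted} to a quasicompact open $U\subset\DD$ if $U=\spe^{-1}(\cU)$ for an open subset $\cU$ of the exceptional fibre which does not meet the strict transform of $\{s=0\}$. For example, if $\fl\subset\h$, then the blow-up of $(s,[X]-1:X\in\fl)$ is adapted to $\BB(\fl)$, with $\cU$ affine. We call it the standard model of the ball. Any finite set of quasicompact opens has an adapted model. By Macaulayfication \cite[Theorem 5.3]{Ces}, every model is dominated by a Cohen--Macaulay one.

\begin{lemma}\label{lem:reduction}
Let $\cX$ be adapted to $U$. Let $\mathcal I$ be the $s$-saturation of the ideal generated by $I$ in $(\bigoplus_e\fa^e)\otimes_{A_0}A_\infty$.
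\begin{enumerate}
\item The set $\spe(\cZ\cap U)$ is the zero locus of $\mathcal I$ in $\cU$. It has dimension at most $\delta$.
\item If $\zeta\in\cZ\cap U$ and $\spe(\zeta)$ has transcendence degree $\delta$, then $\zeta$ has rank one and is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $\mathcal I$ vanishes on $\spe(\cZ\cap U)$. Conversely, in an $s$-torsion free ring, every prime containing $s$ is the centre of a valuation for which $s$ is a pseudo-uniformiser. Apply this to the quotient of an affine chart by $\mathcal I$, and use Lemma \ref{lem:ideal}. The other assertions follow from Proposition \ref{prop:dim}, with $C$ the completed algebraic closure of $\fp((s))$. Indeed, the residue field of the rank one generisation of $\zeta$ has transcendence degree at least that of $\spe(\zeta)$, and strictly larger if $\zeta$ has higher rank.
\end{proof}

\subsection{Singular support}

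Let $Q$ be a finitely generated $p$-torsion free $\Lambda$-module. For $x$ in $\qp[\g]$ or $\fp[\g]$ and $N$ large, let $x_N$ be its image in $\Lambda[1/p]$ or $\overline\Lambda$ under $[X]\mapsto1+p^NX$. For $a\in\fp[\g]$ we put
\[\omega(a)=\liminf_{N\to\infty}\ p^{-N}\inf_{0\neq\mu\in\overline Q}\big(\overline v(a_N\mu)-\overline v(\mu)\big).\]
If $x$ and $x'$ are supported on $p^{-m}\h$, then $x_Nx'_N$ and $(xx')_N$ agree in the group algebra of $H/H_{2N-2m}$. It follows that $\omega(aa')\geq\omega(a)+\omega(a')$. We also have $\omega(b_i)\geq1$, and $\omega(a^p)=p\,\omega(a)$ because $(a^p)_N=a_{N+1}$. So $p^{-\omega}$ extends by continuity to a power-multiplicative seminorm on $A_\infty$. We call its Berkovich spectrum the \emph{singular support} of $Q$. It consists of the real valuations $v_\xi\geq\omega$, and $\omega=\min_\xi v_\xi$ by \cite[Theorem 1.3.1]{Ber}. Everything in this subsection holds equally for right modules.

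\begin{proposition}\label{prop:ss}
Suppose that $\mathcal D\otimes_\Lambda Q$ is killed by an ideal of finite codimension of $Z(\g)$. Then every point of the singular support is nilpotent. In particular, $\omega=\infty$ on $I$.
\end{proposition}

\begin{proof}
For $\rho>0$ and $x\in\qp[\g]$ put
\[\omega_\rho(x)=\liminf_{N\to\infty}\ \inf_{0\neq\mu\in Q}\big(v_\eps(x_N\mu)-v_\eps(\mu)\big),\qquad\text{where }\eps=\rho p^{-N}.\]
As above, this defines a submultiplicative seminorm, and $\omega_\rho(b_i)\geq\min(1,\rho)$. So it extends to $W(A_\infty)[1/p]$, since $W(A_\infty)$ is the $(p,b_1,\dots,b_d)$-adic completion of $\zp[\g]$. We claim that
\begin{equation}\label{eq:omega}
\min(1,\rho\,\omega(\overline x))\leq\omega_\rho(x)\leq\rho\,\omega(\overline x)\qquad\text{for }x\in W(A_\infty).
\end{equation}
We may assume $x\in\zp[\g]$. The upper bound follows from Lemma \ref{lem:gr}(1), as every $\overline\mu$ has a lift with $v_\eps(\mu)\geq\eps\overline v(\overline\mu)$. For the lower bound it is enough to test on $\mu=\mathbf b^\alpha e_i$. If $\overline x_N$ raises $\overline v$ by $k$, then $x_N\mu=\mu'+p\mu''$, where $\mu'$ is a combination of the $\mathbf b^\beta e_j$ with $|\beta|\geq|\alpha|+k$. By Artin--Rees, $\mu''\in\m^{|\alpha|-O(1)}Q$. This proves \eqref{eq:omega}.

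Applying the lower bound to the $p$-power roots of a Teichm\"uller lift $[a]$, we get $\omega_\rho([a])=\rho\,\omega(a)$. Now let $x=\sum_kp^k[a_k]$. For all $\rho$ outside a countable set, the finite numbers among the $k+\rho\,\omega(a_k)$ are distinct. For such $\rho$, and any $\xi$ in the singular support,
\begin{equation}\label{eq:gauss}
\omega_\rho(x)=\min_k\big(k+\rho\,\omega(a_k)\big)\leq\min_k\big(k+\rho\,v_\xi(a_k)\big).
\end{equation}
The right hand side is a Gauss valuation of the function $x(\xi)$ on the covering space of the curve.

Let $P$ be a $G$-invariant homogeneous polynomial on $\g^\vee$ of degree $j>0$, and let $P_r\in\qp[b_1,\dots,b_d]$ be the partial sums of the series $P(\log(1+b_1),\dots,\log(1+b_d))$. In the chart of $H_N$ this series is the distribution $p^{jN}z$, where $z$ is the constant coefficient operator $P(\partial)$ on $M_n(F)$, evaluated at $1$. Since $z$ is invariant under conjugation, it lies in $Z(\g)$. So on $\mathcal D\otimes Q$ it satisfies a monic equation over $\qp$, of degree $e$ say. For $\eps=\rho p^{-N}$, the numbers $v_\eps(p^{jN}z)$ are bounded below and $(P_r)_N\to p^{jN}z$, both uniformly in $N$. The equation shows that the operator norm of $(p^{jN}z)^e$ tends to $0$ with $N$. Hence $\omega_\rho(P_r^e)\to\infty$ as $r\to\infty$.

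Choose $\rho$ such that \eqref{eq:gauss} holds for all the $P_r^e$. We get $P(\xi)=\lim P_r(\xi)=0$. As this holds for every $P$, the traces of the powers of $\xi$ vanish, and $\xi$ is nilpotent.
\end{proof}

We shall need the following consequence. For $n=2$ and $p>2$ it is due to Sorgdrager \cite{Sor}.

\begin{corollary}\label{cor:GK}
Under the same hypothesis, $\dim\gr\overline Q\leq\delta$.
\end{corollary}

\begin{proof}
In the standard model of $\BB(\h)$, the set $\spe(\cZ\cap\BB(\h))$ is a cone of dimension at most $\delta$ in $\mathbf A^d_{\fp}$. Let $P$ be a homogeneous polynomial of degree $j$ vanishing on it. Then $v_\xi(P(b))>j$ on the singular support, so $\omega(P(b))>j$. The symbol of $P(b)_N$ is $P^{p^N}$, which therefore kills $\gr\overline Q$ for large $N$.
\end{proof}

\section{A Hartogs theorem}\label{s:hartogs}

\subsection{Sweeping by curves}

A \emph{curve} in $\cZ$ is a map $\YY\to\cN\times\Spd\fp((s))$, where $\YY$ is a cofiltered limit of connected finite \'etale covers of a connected affinoid subdomain of the affine line, over an untilt of some field $C$. Its \emph{boundary} is the preimage of the Shilov boundary of that subdomain. It \emph{passes through} the images of its $C$-points. We do not require $s$ to be constant on $\YY$.

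\begin{definition}
Let $Z\subset Z'$ be quasicompact opens of $\cZ$. We say that $Z'$ is \emph{swept} from $Z$ if through every rank one point of $Z'\setminus Z$ there passes a curve contained in $Z'$ with boundary in $Z$. An open subset of $\cZ$ is \emph{accessible} if it is obtained by finitely many sweeps from $\cZ\cap\bigcup_{g\in S}g\BB(\h)$, for some finite $S\subset G$.
\end{definition}

Accessible opens are stable under $G$ and under finite unions. Let $\Omega$ be the largest partially proper open subset of $\cZ$ contained in their union. Every compact subset of the Berkovich space of $\Omega$ lies in a single accessible open.

Let $C_0$ be the completed algebraic closure of $\fp((\varpi))$. In the rest of this section fields contain $C_0$, and $v(\varpi)=1$. For $\xi\in\cN(C)$ we define
\[u(\xi)=\sup\{\sigma:\ (\xi,s)\in\Omega\text{ for all }s\text{ in extensions of }C\text{ with }0<v(s)\leq\sigma\}.\]
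The function $u$ is $G$-invariant and $u(\xi)\geq v(\xi)$. It is lower semicontinuous on the Berkovich space of $\cN_{C_0}$, because closed annuli are compact. Our goal is the following.

\begin{theorem}\label{thm:hull}
If $\xi\in\cN(C)$ is regular, then $u(\xi)=\infty$. Hence $\Omega$ contains all regular rank one points of $\cZ$.
\end{theorem}

\subsection{Hitchin flows}

Fix an integer $k\geq1$, a closed point $x$ of $\XX_{C_0}$ with local parameter $\tau$, and a trivialisation of $\cL$ near $x$. Let $\mathbf A^1$ be the affine line over the corresponding untilt of $C_0$. For a nilpotent Higgs field $\xi$ and a point $y$ of $\mathbf A^1$, let $E_y$ be the modification of $\O^n$ at $x$ with lattice
\[\exp(y\xi^k/\tau)\,(B_{\mathrm{dR}}^+)^n.\]
The lattice does not depend on the lift of $y$ to $B_{\mathrm{dR}}^+$, and it is stable under $\xi$. When $E_y$ is trivial, a trivialisation turns $\xi$ into a new nilpotent Higgs field $\xi_y$, well defined up to $G$. So $y\mapsto u(\xi_y)$ is a lower semicontinuous function on an open neighbourhood of $0$ in the Berkovich line. All radii below lie in $|C_0^\times|$.

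\begin{proposition}\label{prop:min}
Let $\xi\in\cN(C)$, and let $D$ be a closed disc around $0$ on which $E_y$ is trivial. Then $y\mapsto u(\xi_y)$ attains its minimum on $D$ at the Gauss point of $D$.
\end{proposition}

\begin{proof}
Let $\Phi$ be the sheaf over $\Spd C_0$ of triples $(\xi',y,\beta)$, where $\xi'\in\cN$ and $\beta$ trivialises the bundle $E_y$ attached to $\xi'$. The map $(\xi',y,\beta)\mapsto(\xi',y)$ is a $G$-torsor over a partially proper open subspace of $\cN_{C_0}\times\mathbf A^1$. The same is true of $(\xi',y,\beta)\mapsto(\xi'_y,y)$, since the flow for time $-y$ undoes the flow for time $y$. The map $\mathbf A^1\to\Spd\fp$ is a composition of cohomologically smooth maps and a profinite torsor. So it is universally open \cite[Proposition 23.11]{Sch}, and it is also partially proper. Hence, for every $l$, the map
\begin{equation}\label{eq:open}
|\Phi\times\mathbf A^{l+1}\times\Spd\fp((s))|\longrightarrow\cZ,\qquad(\xi',y,\beta,a',s)\mapsto(\xi'_y,s)
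\end{equation}
is open and lifts specialisations.

Write $u(y)=u(\xi_y)$, and let $w\in D$. The monodromy of $\Phi$ at the rank one point $(\xi,w)$ is compact, and $\Phi/\GL_n(\O_F)$ is \'etale and partially proper over the base. So over a Berkovich neighbourhood of $(\xi,w)$, the torsor $\Phi$ has a reduction $\Phi_0$ to $\GL_n(\O_F)$. Inside this neighbourhood choose a domain
\[V_a=\{|y-a_0|\leq r_0,\ |y-a_i|\geq r_i\ (1\leq i\leq l)\}\]
whose inequalities are strict at $w$, where the closed discs $|y-a_i|\leq r_i$ are disjoint and lie in $|y-a_0|<r_0$. Such domains form a basis of neighbourhoods of $w$. Let $h=\sigma+\sum_{i\geq1}\lambda_iv(y-a_i)$ with $\sigma,\lambda_i\in\Z[1/p]$.

\emph{Claim. If $h<u$ at the Gauss points of the $l+1$ boundary circles, then $h(w)\leq u(w)$.}

To prove this, let $\xi$ and the centres $a$ vary in a quasicompact Berkovich neighbourhood $T$ of $(\xi,a)$ in $\cN_{C_0}\times\mathbf A^{l+1}$. Take $T$ so small that $\Phi_0$ is defined over the whole family of domains $V_{a'}$, and that $h<u$ at the boundary Gauss points of each of them. This is possible because $u$ is lower semicontinuous. Choose a rational number $\sigma_0>0$ smaller than all the $v(\xi'_y)$ which occur in this family. The conditions
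\[(\xi',a')\in T,\qquad y\in V_{a'},\qquad\beta\in\Phi_0,\qquad\sigma_0\leq v(s)\leq h\]
define a quasicompact open $T'$ in the source of \eqref{eq:open}. Its image $Z'$ is a quasicompact open of $\cZ$. The rank one points of $T'$ at which $y$ is a boundary Gauss point, or $v(s)=\sigma_0$, form a compact set. This set maps into $\Omega$, hence into an accessible open $Z$.

Let $(\xi',y_0,\beta_0,a',s_0)$ be a rank one geometric point of $T'$. Keep $\xi'$ and $a'$ fixed, let $y$ and $\beta$ vary, adjoin $p$-power roots of the $y-a'_i$, and put
\[s=s_0\prod_{i\geq1}\Big(\frac{(y-a'_i)^\flat}{(y_0-a'_i)^\flat}\Big)^{\lambda_i}.\]
Then $v(s)-h$ is constant. Restrict to the locus $v(s)\geq\sigma_0$ and take the connected component of the given point. The result is a curve in $Z'$ with boundary in $Z$. Thus $Z\cup Z'$ is swept from $Z$, and it is accessible. A rank one point of $T'$ above $(\xi,a,w)$ with $\sigma_0<v(s)<h(w)$ has its closure in $T'$, so its image lies in $\Omega$. The points with $v(s)\leq\sigma_0$ map to $\Omega$ by the choice of $\sigma_0$. This proves the claim.

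Now suppose that the minimum $u_0$ of $u$ on $D$ is smaller than its value at the Gauss point. On the path from a point where the minimum is attained to the Gauss point, let $w$ be the last point with $u(w)=u_0$. For a small $V_a$ around $w$ we have $u>u_0$ at the outer Gauss point, and $u\geq u_0$ at the inner ones. With real coefficients, the functions $h$ are the harmonic functions on $V_a$, and they take arbitrary boundary values. Take the one which equals $u_0$ at the inner points and is slightly larger at the outer one. It satisfies $h(w)>u_0$. After lowering it slightly and approximating its coefficients, we obtain a contradiction with the claim.
\end{proof}

We also need a supply of points $x$. Let $\pi_F$ be a uniformiser of $F$. For $a\in\overline{\mathbf F}_p^\times$, let $x_a\in\XX_{C_0}$ be the point $\pi_F=[a\varpi]$.

\begin{lemma}\label{lem:generic}
Let $W$ be a finite dimensional $F$-vector space of sections of a line bundle on $\XX_C$. For all but finitely many $a$, no non-zero element of $W$ vanishes at $x_a$.
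\end{lemma}

\begin{proof}
See the sections as functions on the covering space of the curve, and consider their symbols for the Gauss valuation with $|\pi_F|=|[\varpi]|$. Up to a unit, these are Laurent polynomials in the symbol of $\pi_F/[\varpi]$. If a function vanishes at $x_a$, then its symbol vanishes at $a$. The symbol is locally constant on $W\setminus\{0\}$ and $\mathbf P(W)$ is compact, so only finitely many zeros occur.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hull}}

We prove more generally that $u(\xi)=\infty$ if $\xi$ is a direct sum of regular nilpotent Higgs fields on trivial bundles. We call the summands blocks. In a block $E$ of rank $m$, put $E_i=\ker\xi^i$ and $L_i=E_i/E_{i-1}$. Then $\deg E_i\leq0$.

Suppose that there is a counterexample, over some field. Choose one with the largest number of blocks. Among these, choose one for which $-\sum\deg E_i$ is minimal, and then one for which $\sum\dim_FH^0(E_i)$ is minimal. The sums are over all blocks and all $0<i<m$. Since $u(0)=\infty$, some block has rank at least $2$.

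\emph{Step 1. We have $\deg E_i<0$ for $0<i<m$.} Otherwise $E_i=W\otimes\O$ for an $F$-subspace $W$. The closure of $G\xi$ then contains the Higgs field obtained by replacing $E$ by $E_i\oplus E/E_i$. By lower semicontinuity this is a counterexample with more blocks.

\emph{Step 2. We have $H^0(E_{m-1})=0$ in each block.} Otherwise let $i<m$ be minimal with $W=H^0(E_i)\neq0$. Then $W$ embeds in $H^0(L_i)$, and $\mathcal Q=E_i/(W\otimes\O)$ has negative slopes. Let $j$ be minimal with $E_j\not\subset W\otimes\O$. We have $j<i$, since otherwise $E_i=W\otimes\O$, against Step 1. Put $k=i-j$. By Lemma \ref{lem:generic} we can choose $x$ at which none of the following vanish: the map $\xi^k:L_i\to L_j\otimes\cL^k$, the map $L_j\to\mathcal Q$, and the non-zero elements of $W\subset H^0(L_i)$.

Consider the flow attached to $k$ and $x$. It preserves the blocks and the degrees of the $E_l$. Let $y$ run through the Gauss points of a sequence of discs shrinking to $0$. By Proposition \ref{prop:min}, each $\xi_y$ is a counterexample. Choose trivialisations of the blocks which converge to the given ones at $y=0$. After passing to a subsequence, the subspaces $H^0(E_{l,y})\subset F^m$ converge in the Grassmannian to subspaces of $H^0(E_l)$. By minimality their dimensions are those of the $H^0(E_l)$. Hence there are sections $e_y\in H^0(E_{i,y})$ which converge to some $e\neq0$ in $W$.

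All the $E_{i,y}$ are contained in the modification $E^+=E_i+\tau^{-1}E_j+\tau^{-n}E_{j-1}$ of $E_i$ at $x$. A section of $E^+$ has a polar part $\mathrm{res}\in\tau^{-1}L_j/L_j$ and a value $\mathrm{ev}\in L_i/\tau L_i$. We identify these two lines by $\xi^k/\tau$. By the definition of the flow,
\[\mathrm{res}(e_y)=y\cdot\mathrm{ev}(e_y).\]
The map $\mathrm{res}$ factors through the sections of the image $\mathcal Q^+$ of $E^+$ in $\mathcal Q[1/\tau]$. The quotient $\mathcal Q^+/\mathcal Q$ has length one, so $\mathcal Q^+$ has slopes $\leq0$ and its sections are defined over $C$. Thus $z=\mathrm{res}(e_y)/\mathrm{ev}(e)$ is a $C$-point of $\mathbf A^1$. On the other hand, $|\mathrm{ev}(e_y)/\mathrm{ev}(e)-1|<1$ when the disc is small. It follows that $|z-y|<|y|$, which is impossible at the Gauss point of a disc around $0$.

\emph{Step 3. Conclusion.} Let $m$ be the largest rank of a block, and take $k=m-1$. The flow is trivial on the smaller blocks. In a block $E$ of rank $m$, the space $H^0(E)$ embeds in $H^0(L_m)$ by Step 2. Choose $x$ such that, in each such block, neither the non-zero elements of this space nor the map $\xi^{m-1}:L_m\to L_1\otimes\cL^{m-1}$ vanish at $x$. Then
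\[E'=\ker(E\to L_m/\tau L_m)\]
has degree $-1$ and no sections, so its non-zero subbundles have degree at most $-1$. Consequently, \emph{every} bundle containing $E'$ with colength one has degree $0$ and slopes $\leq0$, and is trivial.

Let $e$ be a local generator of $E/E'$. Then $E_y=E'+B_{\mathrm{dR}}^+(e+y\xi^{m-1}e/\tau)$. This family extends to $\mathbf P^1$, with fibre $E_\infty=E'+\tau^{-1}E_1$ at infinity, and all its members are trivial and stable under $\xi$. Proposition \ref{prop:min}, for larger and larger discs, and lower semicontinuity at $\infty$ give $u(\xi_\infty)\leq u(\xi)$. So $\xi_\infty$ is a counterexample with the same number of blocks. But in the blocks of rank $m$, each $E_i$ with $0<i<m$ has been replaced by $E_i+\tau^{-1}E_1$, which has larger degree. This contradicts the choice of $\xi$.\qed

\subsection{Complete curves in the special fibre}

Iwasawa modules are only approximately sheaves on $\DD$. We therefore need a form of Theorem \ref{thm:hull} which involves only a special fibre. We say that an irreducible variety $W$ over $\fp$ is \emph{covered by complete curves} if, after extending the ground field, it contains a complete irreducible curve through a point above the generic point of $W$.

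\begin{theorem}\label{thm:special}
There are a finite set $S\subset G$, a lattice $\fl=p^a\h\subset\h$, a quasicompact open $U\subset\DD$ and a Cohen--Macaulay model $\cX$ with the following properties.
\begin{enumerate}
\item We have $g\fl g^{-1}\subset\h$ for $g\in S$, and $U$ contains $\BB(p\fl)$ and $U_0=\bigcup_{g\in S}g\BB(\fl)$.
\item The model $\cX$ is adapted to $U$ and dominates the standard models of all these balls.
\item Every $\delta$-dimensional component of $\cW=\spe(\cZ\cap U)\subset\cU$ which does not meet $\cU_0$ is covered by complete curves.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Sigma$ be the set of points of $\cZ\cap\BB(p\h)$ whose specialisation in the standard model has transcendence degree $\delta$. By Lemma \ref{lem:reduction}, it is the preimage of a finite set, hence quasicompact, and it consists of regular rank one points. By Theorem \ref{thm:hull} it lies in an accessible open, which comes from some finite set $S$. Multiplication by $p^a$ on $\g$ induces an automorphism of $\cN$ commuting with $G$. So we can replace $\h$ by $\fl=p^a\h$ in this statement, keeping $S$, and we take $a$ large enough for (1). We obtain quasicompact opens $U_0\subset\dots\subset U_r$ of $\DD$ such that $\cZ\cap U_i$ is swept from $\cZ\cap U_{i-1}$ and $\Sigma\subset U_r$. Put $U=U_r\cup\BB(p\fl)$, and choose $\cX$ as in (2) and adapted to all the $U_i$.

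Let $W$ be a component as in (3), with generic point $\eta=\spe(\zeta)$, where $\zeta\in\cZ\cap U$. The point $\zeta$ has rank one. If $\zeta\notin U_r$, then $\zeta\in\BB(p\fl)\setminus\Sigma$. In this case the projective morphism from the part of $\cU$ corresponding to $\BB(p\fl)$ to the special fibre of the standard model contracts $W$, and its fibres provide the curves.

Otherwise let $i\geq1$ be minimal with $\zeta\in U_i$, so that $\eta\notin\cU_{i-1}$. Choose a curve $\YY$ through $\zeta$, contained in $\cZ\cap U_i$ and with boundary in $U_{i-1}$. Let $\kappa$ be the residue field of its ground field. We get a spectral map $\spe:|\YY|\to\cW_\kappa$, whose image contains a closed point $z$ above $\eta$. No boundary point maps to a point above $\eta$. So $\spe^{-1}(z)$ is a non-empty proper closed constructible subset of the connected space $|\YY|$, and it is not stable under generisation. Hence there is a rank one point $w\in\YY$ such that $\spe(w)$ is a strict generisation of $z$.

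The residue field of $w$ has transcendence degree at most one over $\kappa$, so the closure $\Gamma$ of $\spe(w)$ is a curve through $z$. Since $\eta$ is a generic point of $\cW$, the point $\spe(w)$ also lies above $\eta$. Therefore $\Gamma\subset W_\kappa$, and $w$ is not a boundary point. The latter implies that every valuation over $\kappa$ of the residue field of $w$ defines a point of $\YY$, and so has a centre on $\Gamma$. Thus $\Gamma$ is complete.
\end{proof}

\section{Microlocalisation}\label{s:micro}

In this section $\Pi$ satisfies the hypotheses of Theorem \ref{thm:main}, and we keep the notation of Theorem \ref{thm:special}.

\subsection{The lattice}\label{ss:lattice}

We may assume $\Pi\neq0$. Let $M$ be the dual of a $G$-stable lattice. Its largest submodule of dimension less than $\delta$ is $G$-stable, so it vanishes by (b). By Corollary \ref{cor:GK}, $M$ is pure of grade $c$. The right module $M^\dagger=\Ext^c_\Lambda(M,\Lambda)$ is $p$-torsion free, because $\overline M$ has grade $c+1$ over $\Lambda$. The same holds for $M^{\dagger\dagger}$. By the flatness of $\mathcal D$, the module $M^\dagger$ satisfies the hypothesis of Proposition \ref{prop:ss}.

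Choose a finite free resolution $P_\bullet\to M^\dagger$, and put
\[\cC_i=\Hom_\Lambda(P_{c-i},\Lambda).\]
This is a complex in homological degrees $\leq c$, with differential $\partial$ and $H_0(\cC)=M^{\dagger\dagger}$.

By \S\ref{ss:dim}, $M[1/p]\cap M^{\dagger\dagger}$ is the largest lattice $M'\supset M$ in $M[1/p]$ with $j(M'/M)\geq c+2$. This description does not change when $H$ is shrunk, so this lattice is $G$-stable. \emph{We replace $M$ by it from now on.} Then $Q=\cC_0/\partial\cC_1$ contains $M$, and both $Q$ and $Q/M$ are $p$-torsion free.

\subsection{Local valuations}

A \emph{chart} is a subset $V\subset U$ defined by the affine open $\Spec A_0[[s]][\fa/\gamma]$ of a model, for some $\gamma\in\fa$. We write $B(V)$ for the $\gamma$-adic completion of $A_0[[s]][\fa/\gamma]$. In this ring each of $s$ and $\gamma$ divides a power of the other. After replacing the ideal $\fa$ of $\cX$ by a power, we can cover $U$ by charts $V_1,\dots,V_r$ of $\cX$ in such a way that each ball in Theorem \ref{thm:special} is a union of some of them. We also use their intersections, and the chart $V_*=\BB(p\fl)$ of the standard model. Let $\mathcal V_0$ be the set of those $V_i$ which lie in some $g\BB(\fl)$ with $g\in S$.

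For an integer $L\geq1$, let $\O_L=\zp[s]/(s^L-p)$.

\begin{lemma}\label{lem:lift}
For $L$ and $N$ large, there are $s$-torsion free $\O_L[[\h]]$-algebras $B_L(V)$, with right actions of $\Lambda_N$ extending \eqref{eq:action}, which are compatible with restriction. For each $j$, if $L$ and $N$ are large enough, then $B_L(V)/s^j=B(V)/s^j$, and $1+p^NY$ acts on this quotient as multiplication by $[Y]$.
\end{lemma}

\begin{proof}
Let $\widetilde\fa$ be the preimage of $\fa$ in $\zp[[\h]][[s]]$, lift $\gamma$, and let $\widetilde B$ be the $\gamma$-adic completion of $\zp[[\h]][[s]][\widetilde\fa/\gamma]$. It is a noetherian ring in which $p$ and $\gamma$ are non-zero-divisors, and $B(V)$ is the quotient of $\widetilde B/p$ by its $\gamma$-power torsion. Say that this torsion is killed by $\gamma^e$. We define $B_L(V)$ as the quotient of $\widetilde B/(p-s^L)$ by its $\gamma$-power torsion.

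Suppose that $\gamma^{e+i}$ divides $s^L$, with $i\geq1$. For $y\in\widetilde B[1/\gamma]$, an induction on the order of the pole shows that $py\in\widetilde B$ if and only if $(p-s^L)y\in\widetilde B$, and that in this case $y\in\gamma^{-e}\widetilde B$. Hence $B_L(V)/\gamma^i=B(V)/\gamma^i$. For large $i$ it follows that $s$ divides a power of $\gamma$ in $B_L(V)$, so this ring is $s$-torsion free.

For $h\in H_N$, the automorphism $h_*$ is congruent to the identity modulo a power of the maximal ideal which tends to infinity with $N$. So it extends to $\widetilde B$, where it is the identity modulo a power of $\gamma$ tending to infinity. Formula \eqref{eq:action} then defines a continuous action. Restriction to an intersection of charts is clear. If $V\subset V_*$, then $p$ and the elements $[X]-1$, for $X\in p\fl$, are divisible by $s$ in $B_L(V)$, which gives the map $B_L(V_*)\to B_L(V)$.
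\end{proof}

We put
\[\cC(V)=B_L(V)\otimes_{\Lambda_N}\cC=\Hom_{\Lambda_N}(P_{c-\bullet},B_L(V)).\]
An element $\mu$ of $M\otimes\O_L[1/p]$ is represented by a cycle in $\cC_0\otimes\O_L[1/p]$, and we define
\[v_V(\mu)=\sup\{j\in\Z:\ 1\otimes\mu\in s^j\cC_0(V)+\partial\,\cC_1(V)[1/s]\}.\]

\subsection{The maximum principle}

\begin{proposition}\label{prop:max}
There are integers $N$, $L_0$ and $c_1$ such that, for all $L\geq L_0$ and all $\mu\in M\otimes\O_L[1/p]$,
\[v_{V_*}(\mu)\geq\min_{V\in\mathcal V_0}v_V(\mu)-c_1.\]
\end{proposition}

\begin{proof}
Suppose not. Then for each large $N$ there are $L(N)\geq N$ and an element $\mu_N$ such that, after multiplication by a power of $s$,
\begin{equation}\label{eq:bad}
\min_{V\in\{V_1,\dots,V_r,V_*\}}v_V(\mu_N)=0,\qquad v_V(\mu_N)\geq N\quad\text{for }V\in\mathcal V_0.
\end{equation}
We pass to a limit in which everything is commutative and of characteristic $p$.

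\emph{Step 1. The limit.} Fix a non-principal ultrafilter $\mathfrak U$ on the integers $N$. Let $\bC^+(V)$ be the $s$-adically separated quotient of the ultraproduct of the complexes $\cC(V)$, formed with $N$ and $L(N)$. Its terms are $s$-torsion free and, by a diagonal argument, $s$-adically complete. Put $\bC(V)=\bC^+(V)[1/s]$.

Fix $j$ and $m$. For large $N$, the group $H_N$ acts on $B_L(V)/s^j$ through $H_N/H_{N+l}$, for an $l$ depending only on $j$. Moreover, the chart identifies $H_{N-m}/H_{N+l}$ with the abelian group $p^{-m}\h/p^l\h$. Since $\cC$ is a complex of free $\Lambda_{N-m}$-modules, $\cC(V)/s^j$ is a complex of $B(V)\otimes_{A_0}A_m$-modules, and
\begin{equation}\label{eq:free}
\bC^+_i(V)/s^j=\prod\nolimits_{\mathfrak U}\big((B(V)/s^j)\otimes_{A_0}A_m\big)^{r_N},
\end{equation}
naturally in $V$, for integers $r_N$ which do not depend on $V$. In the limit, $\bC^+(V)$ is a complex of $B(V)\otimes_{A_0}A_\infty$-modules. In terms of $P$, an element $a\in\fp[\g]$ acts by right multiplication by $a_N$.

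\emph{Step 2. The ideal $I$ kills the homology of $\bC(V)$.} By Artin--Rees, the exact complex $\overline P\to\overline{M^\dagger}$ has an $\fp$-linear contraction $\sigma$ which lowers the $\m$-adic filtration by at most a constant. Let $a\in I$ and $j\geq1$, and choose $a'\in\fp[\g]$ congruent to $a$ modulo $(b_1,\dots,b_d)^{j+1}$. By Proposition \ref{prop:ss}, for large $N$ the element $a'_N$ maps $\overline{M^\dagger}$ into $\overline{M^\dagger}\m^{jp^N}$. Right multiplication by $a'_N$ on $\overline P$ commutes with $\partial$, and it is $\Lambda_N$-linear modulo $\m^{jp^N}$.

Define a $\Lambda_N$-linear map $\theta$ of degree one, inductively on a $\Lambda_N$-basis of $\overline P$, by $\theta(e)=\sigma(ea'_N-\theta\partial e)$. By induction on the degree, $a'_N-\partial\theta-\theta\partial$ has image in $\overline P\m^{jp^N-O(1)}$, which is contained in $\overline P\m_N^{j-d-1}$. The ideal $\m_N^{j-d-1}$ acts as zero on $B(V)/s^i$ if $j$ is large compared with $i$. Letting $j$ tend to infinity slowly with $N$, we find that $a$ is null-homotopic on $\bC^+(V)$.

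\emph{Step 3. An embedding in a free module.} Let $\cU_m$ be the scheme with underlying space $\cU$ and structure sheaf $(\O_\cX/s)\otimes_{A_0}A_m$. It is quasi-projective and Cohen--Macaulay of pure dimension $d$. By Lemma \ref{lem:reduction}, for $m$ large, $\cW$ is cut out by finitely many homogeneous elements of $\mathcal I$ whose reductions modulo $s$ are defined on $\cU_m$. We call these the equations of $\cW$. Since $\cW$ has codimension at least $c$, prime avoidance gives homogeneous elements $q_1,\dots,q_c\in\mathcal I$ whose reductions cut out a subscheme $\cY\subset\cU_m$ of codimension $c$. These reductions form a regular sequence, and $\cY$ has pure dimension $\delta$ and no embedded components.

On a chart $V$ of $\cX$ we divide the $q_i$ by the appropriate powers of $\gamma$, which is invertible on $\bC(V)$. By \eqref{eq:free} and completeness, the sequence $q$ is then regular on each $\bC_i^+(V)$, and the quotient is $s$-torsion free and complete. So $\bC(V)/q$ is quasi-isomorphic to the Koszul complex of $q$ on $\bC(V)$. By Step 2, $q$ kills the homology of $\bC(V)$. Hence, if $H_i(\bC(V))$ is the highest non-zero homology group, it equals $H_{i+c}(\bC(V)/q)$. As $\bC(V)$ lies in degrees $\leq c$, we conclude that
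\begin{equation}\label{eq:embed}
H_i(\bC(V))=0\quad\text{for }i>0,\qquad H_0(\bC(V))\hookrightarrow\bC_c(V)/q.
\end{equation}
If we use the undivided $q_i$ to form the Koszul complex, this embedding is compatible with restriction.

\emph{Step 4. A non-zero section.} By \eqref{eq:bad} we can represent $\mu_N$ on each $V$ by a cycle in $\cC_0(V)$, divisible by $s^N$ if $V\in\mathcal V_0$. These cycles define classes $\mu_V\in H_0(\bC(V))$, which vanish for $V\in\mathcal V_0$ and are not all zero.

They are compatible with restriction. Indeed, let $V$ be an intersection of charts of $\cX$. Since $H_1(\bC(V))=0$, there is an integer $e$ such that, for $\mathfrak U$-almost all $N$, every $y\in\cC_1(V)$ with $\partial y\in s^e\cC_0(V)$ lies in $s\,\cC_1(V)+\partial\,\cC_2(V)[1/s]$. By iteration, every element of $\cC_0(V)\cap\partial\,\cC_1(V)[1/s]$ lies in $s^{-e}\partial\,\cC_1(V)$. So the differences of our cycles remain boundaries in the limit.

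By Tate's acyclicity theorem, the augmented \v Cech complex of the rings $B(V)$ for the cover of $V_*$ has cohomology killed by a power of $s$. By \eqref{eq:free}, the augmented \v Cech complex of each $\bC_i$ is exact. Together with \eqref{eq:embed}, this shows that $H_0(\bC(V_*))$ embeds in the product of the $H_0(\bC(V_i))$ for $V_i\subset V_*$. Hence some $\mu_{V_i}$ is non-zero. We obtain a non-zero compatible family $\varphi_i\in\bC_c(V_i)/q$, which is killed by $\mathcal I$ and vanishes for $V_i\in\mathcal V_0$.

\emph{Step 5. The contradiction.} Let $\gamma_i\in\fa$ be the element defining $V_i$, and let $e\geq0$ be any integer. Multiply the family by a power of $s$ so that all the $\gamma_i^e\varphi_i$ lie in $\bC_c^+(V_i)/q$, and not all of them are divisible by $s$. Now reduce modulo $s$ and use \eqref{eq:free}. For a suitable $N$ and a suitable coordinate, we get a non-zero section of $\O_\cY(-e)$ which is killed by the equations of $\cW$ and vanishes on $\cU_0$.

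Since $\cY$ has no embedded components, this section is non-zero at the generic point of a $\delta$-dimensional component $W$ of $\cW$ which does not meet $\cU_0$. Take a composition series of the local ring of $\cY$ at that point, and pull it back to $\O_\cY$. The graded pieces are torsion free $\O_W$-modules of rank one, so they embed in $\O_W(e_0)$ for some $e_0$ which depends only on $\cY$. Thus $\O_W(e_0-e)$ has a non-zero section. For $e>e_0$ this is impossible, because $\O(1)$ is ample and $W$ is covered by complete curves.
\end{proof}

\subsection{Comparison of consecutive radii}

\begin{theorem}\label{thm:estimate}
Let $M$ be the lattice of \S\ref{ss:lattice}. There is a constant $c_0$ such that, for all small $\eps\in p^{\Z}$ and all $\mu\in M[1/p]$,
\[v_{\eps/p}(\mu)\geq\min_{g\in S}v_\eps(g^{-1}\mu)-c_0\eps.\]
\end{theorem}

\begin{proof}
Take $N$ as in Proposition \ref{prop:max}, and define $L$ by $\eps=1/(Lp^{N+a})$. We extend scalars to $\O_L$, where $s$ has valuation $1/L=O(\eps)$. After scaling by a power of $s$, it is enough to assume that $v_\eps(g^{-1}\mu)\geq d/L$ for all $g\in S$, and to prove that $v_{\eps/p}(\mu)\geq-O(\eps)$.

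Let $J$ be the augmentation ideal of $\Lambda_{N+a}=\zp[[1+p^N\fl]]$. The orthogonal basis of \S\ref{ss:val} shows that $g^{-1}\mu\in\sum_js^{-j}J^jM\otimes\O_L$. Since $M$ is $G$-stable,
\[\mu\in\textstyle\sum_js^{-j}(gJg^{-1})^jM\otimes\O_L.\]
Let $V\in\mathcal V_0$ lie in $g\BB(\fl)$. For $Y\in g\fl g^{-1}$ we have $[Y]=1$ in $B(V)/s$. By Lemma \ref{lem:lift}, the ideal $gJg^{-1}$ maps $B_L(V)$ into $sB_L(V)$. Hence $v_V(\mu)\geq0$. Proposition \ref{prop:max} now gives $v_{V_*}(s^{c_1}\mu)\geq0$.

In the chart of $H_N$, the elements $([X]-1)/s$ with $X\in p\fl$ satisfy $v_{\eps/p}\geq0$. So $B_L(V_*)$ maps, compatibly with the right action of $\Lambda_N$, to the unit ball of the completion of $\Lambda_N\otimes\O_L[1/p]$ for $v_{\eps/p}$. It follows that $v_{\eps/p}(s^{c_1}\mu)\geq0$ for the quotient valuation of $Q=\cC_0/\partial\cC_1$. By Lemma \ref{lem:gr}(2), the valuation of $M$ differs from this one by $O(\eps)$.
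\end{proof}

\section{Applications}\label{s:app}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}

Let $\Pi^0$ be the lattice dual to $M$. Fix $\eps\in p^\Z$ so small that Theorem \ref{thm:estimate} holds for $\eps$ and all smaller powers of $p$, and that $2c_0\eps<1/2$. The errors in that theorem form a geometric series. So for every $j\geq1$,
\[v_{\eps/p^j}(\mu)\geq\min_{g\in S^j}v_\eps(g^{-1}\mu)-2c_0\eps,\]
where $S^j$ is the set of products of $j$ elements of $S$.

Let $x\in\Pi^\la$ be non-zero, and choose $j$ with $v_{\eps/p^j}(x)>v(x)-1/2$. Embed $M[1/p]$ in $\bigoplus_{g\in S^j}M[1/p]$ by $\mu\mapsto(g^{-1}\mu)_g$, and extend the functional $x$ by the Hahn--Banach theorem. We obtain
\begin{equation}\label{eq:decomp}
x=\sum_{g\in S^j}g\,x_g,\qquad x_g\in\Pi_\eps,\qquad v_\eps(x_g)>v(x)-1.
\end{equation}
This proves (2).

Let $\phi$ be a continuous equivariant map from $\Pi^\la$ to a unitary Banach representation. It is bounded on the Banach space $\Pi_\eps$. By \eqref{eq:decomp} and unitarity, it is bounded for the norm of $\Pi$. Since $\Pi^\la$ is dense, $\phi$ extends uniquely to $\Pi$. This proves (1).

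Finally, every class in $\Pi^0/p$ has a representative $x\in\Pi^\la$. In \eqref{eq:decomp} we then have $v_\eps(x_g)>-1$. So $x_g\in\Pi^0$, and $\langle\mathbf b^\alpha e_i,x_g\rangle$ is divisible by $p$ whenever $|\alpha|\geq1/\eps$. Hence the reductions of all the $x_g$ lie in a fixed finite dimensional subspace of $\Pi^0/p$. This proves (3).\qed

\begin{remark}
Conclusions (1) and (2) pass from a closed subrepresentation of finite codimension to the whole representation. For them it is therefore enough to assume, instead of (b), that every quotient of dimension less than $\delta$ is finite dimensional. For $\GL_2(\qp)$ we have $\delta=1$, so this is automatic. In that case we recover the theorem of \cite{CD}, for all representations satisfying (a), without using $(\varphi,\Gamma)$-modules.
\end{remark}

\subsection{Proof of Theorem \ref{thm:patch}}\label{ss:patch}

We recall what we need from \cite[\S2]{CEG}. There are a power series ring $S_\infty$ in $l$ variables over $\O_K$, a complete noetherian local $S_\infty$-algebra $R_\infty$, and an $R_\infty[G]$-module $M_\infty$ which is finite projective over $S_\infty[[H]]$. For each maximal ideal $\mathfrak p$ of $R_\infty[1/p]$, the fibre $M_\infty[1/p]/\mathfrak p$ is dual to an admissible unitary representation. The representation $V(r)$ is obtained from a point $\mathfrak p$ above $r$.

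The ring $R_\infty$ is a power series ring over a completed tensor product of three kinds of rings: the framed deformation ring of $\overline r$, potentially crystalline deformation rings, and a formally smooth ring. The first has relative dimension $n^2(f+1)$ by \cite{BIP}, and its generic fibre is regular at $r$ if $\Hom(r,r(1))=0$. The second kind have regular generic fibres \cite[Theorem 3.3.8]{Kis}. With the number of variables given in \cite[\S2]{CEG}, it follows that $R_\infty[1/p]$ has dimension $l+c$ and is regular at $\mathfrak p$.

By \cite{DPS}, all the fibres of $M_\infty[1/p]$ have an infinitesimal character. This gives (a). By Corollary \ref{cor:GK}, they all have dimension at most $\delta$. We deduce (b) by a variant of the flatness argument of \cite{GN}.

By prime avoidance, choose $z_1,\dots,z_{l+c}\in\mathfrak p$ which generate $\mathfrak p$ locally, and such that $R_\infty[1/p]/(z)$ is artinian. Each $M_\infty[1/p]/(z)^k$ has a finite filtration by quotients of fibres, so it has dimension at most $\delta$. By Artin--Rees, the homology groups of the Koszul complex $\mathcal K$ of $z$ on $M_\infty[1/p]$ are subquotients of finite sums of these modules. Now $S_\infty[[H]][1/p]$ is the Iwasawa algebra of $\zp^l\times H$, and over it these homology groups have grade at least $l+d-\delta=l+c$.

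On the other hand, $\mathcal K$ is a complex of finite projective modules of length $l+c$. So its dual has a single cohomology group, in degree $l+c$, and that group has grade at least $l+c$. Dualising again and using \S\ref{ss:dim}, we see that $H_0(\mathcal K)$ is zero or pure of grade $l+c$. The dual of $V(r)$ is a direct summand of $H_0(\mathcal K)$. Its largest $\Lambda$-submodule of dimension less than $\delta$ is stable under $S_\infty$ and has grade greater than $l+c$, so it is zero. This is (b).\qed

\end{document}
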